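\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathrsfs,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

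\title[Analyticity on coverings of polynomial growth]{Large-scale analyticity and unique continuation on coverings of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniformly elliptic equations whose coefficients are measurable and periodic with respect to an arbitrary group of polynomial growth, and we determine exactly which groups force the solutions to be analytic on large scales. The large-scale $C^{m,1}$ estimate holds with a constant exponential in $m$, down to scales linear in $m$, if and only if the group is virtually abelian or virtually a lattice in a M\'etivier group, such as the Heisenberg group. For these groups we deduce a three-ball theorem with an exponentially small error and a Liouville theorem for solutions of slow exponential growth. For all the other groups, and every coefficient field, the three-ball inequality fails, however slowly its error term is allowed to decay.
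\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and informal summary of results}
Let $M$ be a connected, noncompact Riemannian manifold on which a group $\Gamma$ acts by isometries, freely and properly discontinuously, with closed quotient $M_0$. Our subject is the equation
\begin{equation}\label{e.pde}
-\nabla\cdot\a\nabla u=0,
\end{equation}
where $\a$ is a measurable, $\Gamma$--invariant field of symmetric endomorphisms of $TM$ such that, for some $\Lambda\in[1,\infty)$,
\[
|v|^2\le v\cdot\a v\le\Lambda|v|^2,\qquad\forall v\in TM.
\]
We assume that $M$ has polynomial volume growth. The classical setting of periodic homogenization is $M=\R^d$ and $\Gamma=\Z^d$.

In the classical setting, Avellaneda and Lin~\cite{AL} identified the entire solutions of polynomial growth as polynomials with periodic coefficients. Armstrong, Kuusi and Smart~\cite{AKS} then showed that, on scales larger than the degree, these functions approximate an arbitrary solution as accurately as Taylor polynomials approximate a harmonic function. They called this property \emph{large-scale analyticity}. It yields a three-ball inequality with an exponentially small error, even though unique continuation itself can fail for such coefficients~\cite{Fil}. See~\cite{KZ,AKS2} for related estimates.

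The theory of any fixed finite order does not require $\Gamma$ to be commutative. Alexopoulos~\cite{A1,A2} carried it over to Lie groups and discrete groups of polynomial growth, where he proved Taylor formulas and Liouville theorems; see also~\cite{MPTY}. One may therefore ask whether large-scale analyticity and unique continuation are also consequences of periodicity and polynomial growth alone.

We show that they are not, and we find the exact dividing line (Theorem~\ref{t.analyticity}). It depends only on the group. Both properties hold for the discrete Heisenberg group $H$, for instance, while both fail for $H\times\Z$ and for every torsion-free nilpotent group of step at least three. We know of no earlier large-scale analyticity estimate for a group which is not virtually abelian.

The proof in~\cite{AKS} starts from an observation of Moser and Struwe~\cite{MS}: differences of translates of a solution are solutions, so the Caccioppoli inequality can be iterated. On the Heisenberg group this bounds $k$ central differences of a bounded solution in a ball of radius $R$ by $(Ck^2/R^2)^k$. That is Gevrey regularity of order two, whereas analyticity corresponds to $(Ck/R^2)^k$. For the homogenized operator, which is a sub-Laplacian, the gap is closed by the analytic hypoellipticity theorems of Treves~\cite{Tr}, Tartakoff~\cite{Ta} and M\'etivier~\cite{Me}. Their proofs require analytic coefficients, and a homogenization estimate with an algebraic error is far too weak to transfer their conclusion to~\eqref{e.pde}.

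Our remedy is to iterate the Caccioppoli inequality on a different space. The Green function solves an elliptic equation on $\Gamma\backslash(M\times M)$. In that space, conjugation by a generator of $\Gamma$ is a move of bounded length, although it produces a large central translation. This recovers the missing factor of $k$ at low central frequencies. The high frequencies are then shown to be exponentially small by applying the same estimate at every smaller scale.

For the converse we construct approximate solutions of the homogenized equation which grow only exponentially, but decay faster than any exponential in some directions. In step two they are modeled on the example of Baouendi and Goulaouic~\cite{BG}. In higher step, as Helffer~\cite{He} observed, one needs an eigenvalue of a non-selfadjoint quadratic pencil. Such eigenvalues were found for various classes of pencils in~\cite{PR,Ch,CHL,HRW}. Following~\cite{CHL}, we detect them by a trace. We evaluate the trace by the Feynman--Kac--It\^o formula, which allows us to treat all the remaining groups at once.

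\subsection*{Statement of the main results}
By the theorems of Gromov~\cite{Gr} and Malcev (see~\cite[Chapter II]{Ra}), after passing to a subgroup of finite index we may assume that $\Gamma$ is a lattice in a simply connected nilpotent Lie group $G$. Let $\g=\g_1\supseteq\g_2\supseteq\cdots$ be the lower central series of its Lie algebra. We call $\g$ \emph{nonsingular} if
\begin{equation}\label{e.nonsing}
\g_3=0\qquad\text{and}\qquad[X,\g]=\g_2\quad\text{for every }X\in\g\setminus\g_2.
\end{equation}
Thus $\g$ is nonsingular exactly when $G$ is abelian or a M\'etivier group. The latter class contains all groups of Heisenberg type.

Fix a Malcev basis $e_i=\exp X_i\in\Gamma$, $1\le i\le n$, with weights $1=\nu_1\le\dots\le\nu_n$. This means that each $g\in G$ is uniquely of the form $e_1^{\xi_1}\cdots e_n^{\xi_n}$ with $\xi\in\R^n$, that $\Gamma$ corresponds to $\xi\in\Z^n$, and that $\g_j$ is spanned by the $X_i$ with $\nu_i\ge j$. For $\alpha\in\N^n$ put $\deg\alpha:=\sum\nu_i\alpha_i$. Let $\P_m$ be the space of functions on $G$ spanned by the monomials $\xi^\alpha$ with $\deg\alpha\le m$. The role of the harmonic polynomials is played by
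\[
\A_m^0:=\bigl\{\psi\text{ solving~\eqref{e.pde} in }M\,:\,\gamma\mapsto\psi(\gamma x)\text{ belongs to }\P_m|_\Gamma\text{ for all }x\in M\bigr\}.
\]
We fix $o\in M$, write $B_r(x)$ for geodesic balls, and set
\[
B_r:=B_r(o),\qquad\|u\|_r:=\sup_{B_r}|u|.
\]
A \emph{solution} is a continuous weak solution of~\eqref{e.pde}. Unless stated otherwise, the constants $C<\infty$ and $c>0$ depend only on $\Lambda$ and the fixed geometric data.

\begin{theorem}[Large-scale analyticity]\label{t.analyticity}
For every $\a$, the following are equivalent.
\begin{enumerate}
\item[(i)] The Lie algebra $\g$ is nonsingular.
\item[(ii)] There is a constant $C$ with the following property. Given $m\in\N$, $R\ge C(m+1)$ and a bounded solution $u$ in $B_R$, one can find $\psi\in\A^0_m$ with
\begin{equation}\label{e.Cm1}
\|u-\psi\|_r\le\Bigl(\frac{Cr}{R}\Bigr)^{m+1}\|u\|_R,\qquad\forall r\in[m+1,R].
\end{equation}
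\item[(iii)] There are $\tau,\alpha\in(0,1)$, a constant $C$ and a function $\omega$ with $\omega(R)\to0$ as $R\to\infty$, such that every bounded solution $u$ in $B_R$, $R\ge1$, satisfies
\begin{equation}\label{e.weak}
\|u\|_{\tau R}\le C\|u\|_{\tau^2R}^{\alpha}\|u\|_R^{1-\alpha}+\omega(R)\|u\|_R.
\end{equation}
\end{enumerate}
If (i) holds, the constant in (ii) depends on $\a$ only through $\Lambda$.
\end{theorem}

The point of~(ii) is that $C$ is independent of $m$. For $M=\R^d$ and $\Gamma=\Z^d$, statement~(ii) is~\cite[Theorem 1.1]{AKS} for symmetric coefficients. Our proof does not use that theorem. Statement~(iii) is deliberately weak, so the theorem is a dichotomy: either solutions are analytic on large scales, or smallness does not propagate with any H\"older exponent.

Taking $m$ proportional to $R$ gives an approximation with exponential accuracy.

\begin{corollary}\label{c.exp}
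Let $\g$ be nonsingular. If $R\ge C$ and $u$ is a bounded solution in $B_R$, then $\|u-\psi\|_{cR}\le\exp(-cR)\|u\|_R$ for some $\psi\in\A^0_{\lfloor R\rfloor}$.
\end{corollary}

For entire solutions which do not grow too quickly, the error can be removed.

\begin{theorem}[Liouville theorem]\label{t.Liouville}
Let $\g$ be nonsingular, let $\delta\in(0,c]$, and let $u$ be a solution in $M$ with $\|u\|_R\le\exp(\delta R)$ for all $R\ge1$. Then there are $\psi_m\in\A_m^0$ such that
\[
\|u-\psi_m\|_{m+1}\le(C\delta)^{m+1},\qquad\forall m\in\N.
\]
In particular, $u$ is the sum of an absolutely and locally uniformly convergent series of solutions of polynomial growth.
\end{theorem}

It also follows that the weak inequality~\eqref{e.weak} improves itself.

\begin{theorem}[Three-ball theorem]\label{t.quc}
Let $\g$ be nonsingular and $\alpha\in(0,\frac12)$. There is $\tau_0>0$, depending also on $\alpha$, such that for $\tau\in(0,\tau_0]$, $R\ge1$ and every bounded solution $u$ in $B_R$,
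\[
\|u\|_{\tau R}\le2\tau^{-1}\|u\|_{\tau^2R}^\alpha\|u\|_R^{1-\alpha}+4\exp(-c\tau^2R)\|u\|_R.
\]
\end{theorem}

We do not obtain a noncommutative version of the result in~\cite{AKS} on the absence of small eigenvalues, and we do not address the absolute continuity conjecture discussed there. The proof in~\cite{AKS} adds a dummy variable, which replaces $\g$ by $\g\oplus\R$. This algebra is singular unless $\g$ is abelian, so Theorem~\ref{t.analyticity} shows that the method is confined to virtually abelian groups.

Section~\ref{s.poly} contains the facts we need about polynomial solutions. We prove (i)$\Rightarrow$(ii) in Section~\ref{s.analyticity} and (iii)$\Rightarrow$(i) in Section~\ref{s.singular}. The implication (ii)$\Rightarrow$(iii) and the three other statements are derived in Section~\ref{s.conseq}.

\section{Heterogeneous polynomials and the homogenized operator}\label{s.poly}

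\subsection{Preliminaries}
Set $T_\gamma u(x):=u(\gamma x)$ and $D_\gamma:=T_\gamma-1$. These operators map solutions to solutions, on suitably shifted domains. We allow solutions to be complex-valued, and we write $\underline L^2$ for the volume-normalized $L^2$ norm. Fix a bounded measurable fundamental domain $\Box$, and a smooth, bounded, connected open set $\cO$ containing the closures of $\Box$ and of all the sets $e_i^{\pm1}\Box$.

Let $\rho(g):=\max_i|\xi_i|^{1/\nu_i}$ and $Q:=\sum\nu_i$. We use three standard facts. The first~\cite{Gu} is that
\begin{equation}\label{e.ballbox}
1+\dist(o,\gamma o)\asymp1+\rho(\gamma),\qquad|B_r(x)|\asymp r^Q\quad(r\ge1).
\end{equation}
The other two follow from volume doubling and the scale-invariant Poincar\'e inequality on $M$; see~\cite{SC1,SC2}. Every solution in a ball $B_r(x)$ satisfies
\begin{equation}\label{e.mv}
|u(x)|\le C\|u\|_{\underline L^2(B_r(x))}.
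\end{equation}
If $Q\ge3$, the minimal Green function $\cG$ exists and
\begin{equation}\label{e.green}
0<\cG(x,y)\le C\dist(x,y)^{2-Q}\qquad\text{when }\dist(x,y)\ge1.
\end{equation}
It is symmetric and satisfies $\cG(\gamma x,\gamma y)=\cG(x,y)$.

Since $G$ is contractible, there is a smooth map $\Phi:M\to G$ with $\Phi(\gamma x)=\gamma\Phi(x)$. We regard the $X_i$ as left-invariant vector fields. For smooth $f$ on $G$,
\begin{equation}\label{e.chain}
\nabla(f\circ\Phi)=\sum_{i=1}^n\omega_i\,(X_if)\circ\Phi,
\end{equation}
where the $\omega_i$ are smooth, $\Gamma$--invariant vector fields on $M$. Define mean-zero correctors $\phi_i\in H^1(M_0)$ and a symmetric matrix $\ahom$ by
\[
\nabla\cdot\a(\omega_i+\nabla\phi_i)=0,\qquad\ahom_{ij}:=\fint_{M_0}(\omega_j+\nabla\phi_j)\cdot\a(\omega_i+\nabla\phi_i).
\]
Let $d$ be the number of indices of weight one, let $V:=\operatorname{span}(X_1,\dots,X_d)$, and let $h:G\to V$ be the homomorphism $h(g):=\sum_{i\le d}\xi_iX_i$. For $i\le d$ we have $\omega_i=\nabla(\xi_i\circ\Phi)$. No nontrivial combination of these fields is the gradient of a periodic function. Hence
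\begin{equation}\label{e.ahom}
(\ahom_{ij})_{i,j\le d}\ge cI.
\end{equation}

A polynomial is controlled by its values on the lattice once the scale exceeds its degree.

\begin{lemma}\label{l.interp}
Let $P=\sum_{\deg\alpha\le m}P_\alpha\xi^\alpha$ have coefficients in a normed space. For $r\ge m+1$,
\begin{equation}\label{e.interp}
\sum_\alpha|P_\alpha|\,r^{\deg\alpha}\le C^{m+1}\max_{\gamma\in\Gamma,\ \rho(\gamma)\le r}|P(\gamma)|.
\end{equation}
Consequently, for $\psi\in\A^0_m$ and $s\ge r\ge C(m+1)$,
\begin{equation}\label{e.growth}
\|\psi\|_s\le C^{m+1}(s/r)^m\|\psi\|_r.
\end{equation}
\end{lemma}

\begin{proof}
Interpolate in the variable $\xi_i$ at the nodes $j\lfloor r^{\nu_i}/(m+1)\rfloor$, $0\le j\le m$. Written in the variable $\xi_i/r^{\nu_i}$, the $j$th Lagrange polynomial has coefficients whose absolute values sum to at most $(3m+3)^m/(j!(m-j)!)$. The sum of these numbers over $j$ is at most $(6e)^m$. Doing this for each variable gives~\eqref{e.interp}. For~\eqref{e.growth}, apply~\eqref{e.interp} with radius $cr$ to $\gamma\mapsto\psi(\gamma x)$, $x\in\Box$, and use~\eqref{e.ballbox}.
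\end{proof}

\subsection{Correcting a heterogeneous polynomial}
In this subsection we assume $\g_3=0$. Then $X_l=\partial_l$ for $l>d$. For $j\le d$, the difference $X_j-\partial_j$ is a linear combination of the operators $\xi_i\partial_l$ with $i\le d<l$. Thus $\g$ maps $\P_m$ into $\P_{m-1}$, and $\P_m$ is invariant under right translations. We set $\P_{-1}:=\P_{-2}:=\{0\}$.

To a function $\Psi:M_0\to\P_m$ we associate the heterogeneous polynomial $\Psi^\sharp(x):=\Psi(x)(\Phi(x))$. By~\eqref{e.chain},
\begin{equation}\label{e.D}
-\nabla\cdot\a\nabla\Psi^\sharp=(\cD\Psi)^\sharp,\qquad\cD:=-(\nabla+\Omega)\cdot\a(\nabla+\Omega),\qquad\Omega:=\sum_i\omega_iX_i.
\end{equation}
In particular, $\Psi^\sharp\in\A_m^0$ whenever $\Psi\in H^1(M_0;\P_m)$ and $\cD\Psi=0$.

We choose a Hilbert norm on $\P_m$ in which $\Omega$ is small, uniformly in $m$. Let $\kappa\ge1$ be a large constant, which will be fixed in Lemma~\ref{l.correct}. Put
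\[
\kappa_1:=\kappa,\qquad\kappa_j:=\kappa^2\quad(1<j\le d),\qquad\kappa_l:=\kappa^4(m+1)\quad(l>d),
\]
and $\|P\|^2:=\sum_\alpha|\partial^\alpha P(0)|^2\prod_i\kappa_i^{2\alpha_i}$. As operators on $\P_m$, we have $\|\partial_j\|\le\kappa_j^{-1}$ and $\|\xi_i\partial_l\|\le m\kappa_i/\kappa_l$. Therefore
\begin{equation}\label{e.small}
\|\partial_1\|\le\kappa^{-1},\qquad\|X_1-\partial_1\|+\sum_{j>1}\|X_j\|\le C\kappa^{-2},
\end{equation}
with $C$ independent of $m$ and $\kappa$.

\begin{lemma}\label{l.correct}
If $\kappa$ is a sufficiently large constant, then for every $m\in\N$ and $\Psi\in H^1(M_0;\P_m)$ there is $\Psi_0\in H^1(M_0;\P_m)$ such that
\[
\cD\Psi_0=0\qquad\text{and}\qquad\|\Psi-\Psi_0\|_{H^1}\le C\|\cD\Psi\|_{H^{-1}}.
\]
\end{lemma}

\begin{proof}
By~\eqref{e.small}, $\cD$ differs from $-\nabla\cdot\a\nabla$ by $O(\kappa^{-1})$ as a map from $H^1$ to $H^{-1}$. For large $\kappa$ it is therefore an isomorphism from the mean-zero functions onto $H^{-1}$ modulo constants, with an inverse bounded independently of $m$. The same is true for functions with values in $\P_{m-1}$.

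For $P\in\P_m$, let $\phi[P]$ be the mean-zero function for which $\cD(P+\phi[P])$ is constant. Denote this constant by $-\mathscr AP$. Since $\cD P$ takes values in $\P_{m-1}$, so does $\phi[P]$. Integration over $M_0$ gives
\[
\mathscr AP=\fint_{M_0}\Omega\cdot\a(\nabla+\Omega)(P+\phi[P])\in\P_{m-2}.
\]
By~\eqref{e.small} and the equation for $\phi_1$, we have $\|\cD(P+\phi_1\partial_1P)\|_{H^{-1}}\le C\kappa^{-2}\|P\|$. Hence $\|\phi[P]-\phi_1\partial_1P\|_{H^1}\le C\kappa^{-2}\|P\|$, and so
\[
\|\mathscr AP-\ahom_{11}\partial_1^2P\|\le C\kappa^{-3}\|P\|.
\]
Integrating twice in $\xi_1$, starting from $\xi_1=0$, gives a right inverse $\P_{m-2}\to\P_m$ of $\partial_1^2$ of norm at most $\kappa^2$. By~\eqref{e.ahom} and a Neumann series, we can fix $\kappa$ so that $\mathscr A:\P_m\to\P_{m-2}$ has a right inverse of norm at most $C$.

Now let $\overline\Psi$ be the mean of $\Psi$. The function $\Psi':=\Psi-\overline\Psi-\phi[\overline\Psi]$ has mean zero, and $\cD\Psi'=\cD\Psi+\mathscr A\overline\Psi$. It follows that $\|\Psi'\|_{H^1}$, and then also $\|\mathscr A\overline\Psi\|$, is at most $C\|\cD\Psi\|_{H^{-1}}$. Choose $P\in\P_m$ with $\mathscr AP=\mathscr A\overline\Psi$ and $\|P\|\le C\|\cD\Psi\|_{H^{-1}}$. Then $\Psi_0:=\overline\Psi-P+\phi[\overline\Psi-P]$ has the required properties.
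\end{proof}

With $\kappa$ fixed, we can compare the norm on $\P_m$ with pointwise values. For $r\ge m+1$,
\begin{equation}\label{e.norms}
\|P\|\le C^{m+1}\max_{\gamma\in\Gamma,\ \rho(\gamma)\le m+1}|P(\gamma)|,\qquad
\sup_{\rho(g)\le r}|P(g)|\le C^{m+1}\Bigl(\frac r{m+1}\Bigr)^m\|P\|.
\end{equation}
The first bound follows from~\eqref{e.interp} and $\alpha!\le(m+1)^{|\alpha|}$. It also holds for polynomials with coefficients in a Hilbert space. The second follows from Taylor's formula and $\sum_\alpha(m+1)^{|\alpha|}/\alpha!\le e^{n(m+1)}$.

\section{Large-scale analyticity}\label{s.analyticity}

Throughout this section $\g$ is nonsingular. The main task is to estimate iterated central differences. We treat low frequencies in Lemma~\ref{l.low} and high frequencies in Lemma~\ref{l.high}. Bounds for the other differences follow, and a discrete Taylor expansion combined with Lemma~\ref{l.correct} then gives~\eqref{e.Cm1}.

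Let $p:=n-d$. We identify the central subgroup $\Gamma\cap\exp\g_2$ with $\Z^p$, and $|z|$ denotes the Euclidean norm. Since $z\in\Z^p$ is central,~\eqref{e.ballbox} gives $\dist(x,zx)\le C|z|^{1/2}$ for every $x\in M$. For $j\le d$ and $\gamma\in\Gamma$,
\begin{equation}\label{e.conj}
e_j\gamma e_j^{-1}=z_j(\gamma)\gamma,\qquad z_j(\gamma):=[X_j,h(\gamma)]\in\Z^p.
\end{equation}
By compactness, the second condition in~\eqref{e.nonsing} implies
\begin{equation}\label{e.metivier}
\sum_{j\le d}|\theta\cdot[X_j,v]|^2\ge c|\theta|^2|v|^2,\qquad\forall\theta\in\R^p,\ v\in V.
\end{equation}

\begin{proposition}[Bounds for central differences]\label{p.central}
For each $A\ge1$ there is a constant $C$, depending also on $A$, such that the following holds. Let $k\ge1$ and $R\ge Ck$, let $z_1,\dots,z_k\in\Z^p$ satisfy $|z_i|\le AR$, and let $u$ be a solution in $B_R(x)$. Then
\[
|D_{z_1}\cdots D_{z_k}u(x)|\le\Bigl(\frac{Ck}R\Bigr)^k\sup_{B_R(x)}|u|.
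\]
\end{proposition}

Each $z_i$ may move points by a distance of order $R^{1/2}$. The proposition says that it behaves like a translation of unit length. In proving it we may assume $p\ge1$, so that $Q\ge4$.

For a trigonometric polynomial $\sigma(\theta)=\sum_z\sigma_ze^{iz\cdot\theta}$, $\theta\in[-\pi,\pi]^p$, set $\sigma(T):=\sum\sigma_zT_z$. The \emph{degree} of $\sigma$ is the largest $|z|$ with $\sigma_z\ne0$. Let $[\sigma]_\ell$ be the least constant such that
\[
|\sigma(T)u(x)|\le[\sigma]_\ell\sup_{B_\ell(x)}|u|
\]
for all $x\in M$ and all solutions $u$ in $B_\ell(x)$. We put $[\sigma]_\ell:=\infty$ unless $\dist(x,zx)<\ell$ for all $x$ and all $z$ with $\sigma_z\neq0$. This quantity is subadditive in $\sigma$ and nonincreasing in $\ell$. Since translates of solutions are solutions,
\begin{equation}\label{e.product}
[\sigma\sigma']_{\ell+\ell'}\le[\sigma]_\ell[\sigma']_{\ell'}.
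\end{equation}
Moreover, for $\ell\ge1$,
\begin{equation}\label{e.multiplier}
[\sigma]_{C\ell}\le C\|\sigma\|_{L^\infty}\qquad\text{if $\sigma$ has degree at most $\ell^2$}.
\end{equation}
Indeed, the $T_z$ are commuting unitary operators, so $\sigma(T)$ has norm at most $\|\sigma\|_{L^\infty}$ on $L^2(M)$. Apply it to $u\indc_{B_{C\ell}(x)}$ and use~\eqref{e.mv} in $B_\ell(x)$.

We also use Jackson's theorem: an $L$--Lipschitz function on the torus is uniformly within $CL/N$ of a trigonometric polynomial of degree at most $N$. The approximant is a convolution with a probability density, so it takes values in $[0,1]$ if the function does.

The next lemma is the only place where~\eqref{e.metivier} is used.

\begin{lemma}[Low frequencies]\label{l.low}
There is a constant $\eta\in(0,1)$ with the following property. Let $\ell\ge C$ and $1\le j\le k\le\ell$. Suppose that $\sigma_1,\dots,\sigma_j$ have degree at most $\ell^2/k$ and satisfy
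\begin{equation}\label{e.symbol}
|\sigma_i(\theta)|\le\ell|\theta|\indc_{\{|\theta|\le\eta/\ell\}}+\frac k\ell.
\end{equation}
Then $[\sigma_1\cdots\sigma_j]_{C\ell}\le(Ck/\ell)^j$.
\end{lemma}

\begin{proof}
Let $\cX$ be the quotient of $M\times M$ by the diagonal action of $\Gamma$. Away from the diagonal, $\cG$ is a weak solution on $\cX$ of the uniformly elliptic equation
\begin{equation}\label{e.doubled}
-\nabla_x\cdot\a(x)\nabla_xf-\nabla_y\cdot\a(y)\nabla_yf=0.
\end{equation}
The group $\Z^p$ acts on functions on $\cX$ by $T_zf(x,y):=f(zx,y)$, and this action preserves~\eqref{e.doubled}. Write $\Phi(y)^{-1}\Phi(x)=\exp(\mathsf h+\mathsf z)$ with $\mathsf h\in V$ and $\mathsf z\in\g_2$, and define two functions on $\cX$ by
\[
w:=1+|\mathsf h|,\qquad N:=|\mathsf h|^2+|\mathsf z|.
\]
The group law and~\eqref{e.ballbox} give
\[
1+N\asymp1+\dist(x,y)^2,\qquad|\nabla N|\le Cw,\qquad T_zw=w,\qquad|T_zN-N|\le|z|.
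\]

\emph{Step 1.} Let $\sigma$ satisfy~\eqref{e.symbol}, and let $f\in H^1(\cX)$ be supported in $\{N\le14\ell^2\}$. We claim that
\begin{equation}\label{e.grushin}
\|w\,\sigma(T)f\|_{L^2(\cX)}\le C\ell\|\nabla f\|_{L^2(\cX)}+\frac k\ell\|wf\|_{L^2(\cX)}.
\end{equation}
Put $\mu(\theta):=\ell|\theta|\indc_{\{|\theta|\le\eta/\ell\}}\le1$. The unitary operators $T_z$ commute with multiplication by $w$. By the spectral theorem it is thus enough to prove $\|w\,\mu(T)f\|_{L^2}\le C\ell\|\nabla f\|_{L^2}$.

The images of the sets $\gamma\Box\times\Box$, $\gamma\in\Gamma$, partition $\cX$ into cells of equal measure. On the cell of index $\gamma$ we have $w\asymp1+|h(\gamma)|$. Let $f_\gamma$ be the mean of $f$ on this cell, and let $\bar f$ be the corresponding piecewise constant function.

We apply the Poincar\'e inequality on $\cO\times\cO$ to $(x,y)\mapsto f(\gamma x,y)$. The mean of this function over $\Box\times\Box$ is $f_\gamma$. Its mean over $e_i^{-1}\Box\times e_i^{-1}\Box$ is $f_{e_i\gamma e_i^{-1}}$, by the invariance of $f$. For $l>d$, its mean over $e_l\Box\times\Box$ is $f_{e_l\gamma}$. Summing over $\gamma$ and using~\eqref{e.conj}, we obtain
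\begin{equation}\label{e.poincare}
\|f-\bar f\|_{L^2}^2+\sum_{\gamma\in\Gamma}\sum_{z\in Z(\gamma)}|f_{z\gamma}-f_\gamma|^2\le C\|\nabla f\|_{L^2}^2.
\end{equation}
Here $Z(\gamma)$ consists of $z_1(\gamma),\dots,z_d(\gamma)$ and the standard basis of $\Z^p$. It depends only on the coset $\Z^p\gamma$.

We have $w\le C\ell$ on the support of $f-\bar f$, so $\|w\,\mu(T)(f-\bar f)\|_{L^2}\le C\ell\|\nabla f\|_{L^2}$. The function $\bar f$ lives on cosets with $|h(\gamma)|\le C\ell$. For these cosets we can ensure, by taking $\eta$ small, that $|z\cdot\theta|\le1$ whenever $z\in Z(\gamma)$ and $|\theta|\le\eta/\ell$. Then~\eqref{e.metivier} gives
\[
(1+|h(\gamma)|)^2\mu(\theta)^2\le C\ell^2\sum_{z\in Z(\gamma)}|e^{iz\cdot\theta}-1|^2.
\]
Plancherel's theorem on each coset and~\eqref{e.poincare} now yield $\|w\,\mu(T)\bar f\|_{L^2}\le C\ell\|\nabla f\|_{L^2}$. This proves~\eqref{e.grushin}.

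\emph{Step 2.} We iterate~\eqref{e.grushin} on the shells
\[
E_t:=\{(7-t)\ell^2<N<(8+t)\ell^2\},\qquad0\le t\le6.
\]
Suppose that $f$ solves~\eqref{e.doubled} in $E_{t+3/k}$. Choose a cutoff $\chi$, depending only on $N$, which equals one on $E_{t+1/k}$, vanishes outside $E_{t+2/k}$, and satisfies $|\nabla\chi|\le Ck\ell^{-2}w$. The Caccioppoli inequality gives
\[
\|\nabla(\chi f)\|_{L^2}\le Ck\ell^{-2}\|wf\|_{L^2(E_{t+3/k})}.
\]
By the bound on the degree, $\sigma_i(T)f$ solves~\eqref{e.doubled} in $E_t$ and agrees there with $\sigma_i(T)(\chi f)$. Hence~\eqref{e.grushin} implies
\[
\|w\,\sigma_i(T)f\|_{L^2(E_t)}\le\frac{Ck}\ell\|wf\|_{L^2(E_{t+3/k})}.
\]
By~\eqref{e.green}, $\|w\cG\|_{L^2(E_6)}\le C\ell^{3-Q/2}$. Set $\sigma:=\sigma_1\cdots\sigma_j$ and $f:=\sigma(T)\cG$. After $j$ iterations and one further use of the Caccioppoli inequality, we get
\begin{equation}\label{e.greenbound}
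\|wf\|_{L^2(E_1)}+\ell^2\|\nabla f\|_{L^2(E_1)}\le\Bigl(\frac{Ck}\ell\Bigr)^j\ell^{3-Q/2}.
\end{equation}

\emph{Step 3.} We pass from the Green function to an arbitrary solution $u$ in $B_{C\ell}(x_0)$ with $|u|\le1$. Let $\chi(y)$ be a cutoff which equals one if $N(x_0,y)\le7\ell^2$, vanishes if $N(x_0,y)\ge8\ell^2$, and satisfies $|\nabla\chi(y)|\le C\ell^{-2}w(x_0,y)$. If $x\in B_1(x_0)$ and $|z|\le\ell^2$, then $\chi=1$ near $zx$. Representing $\chi u$ at these points by means of $\cG$, we find
\[
\sigma(T)u(x)=\int_M\bigl(u\,\nabla\chi\cdot\a\nabla_yf(x,\cdot)-f(x,\cdot)\,\nabla\chi\cdot\a\nabla u\bigr),\qquad x\in B_1(x_0).
\]
For $y$ in the support of $\nabla\chi$ we have $(x,y)\in E_1$ and $w(x_0,y)\le Cw(x,y)\le C\ell$. On this support, the $L^2$ norms of $u$ and $\ell\nabla u$ are at most $C\ell^{Q/2}$. The projection $B_1(x_0)\times M\to\cX$ has bounded multiplicity. Therefore, by~\eqref{e.greenbound},
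\[
\|\sigma(T)u\|_{L^2(B_1(x_0))}\le C\ell^{Q/2-1}\|\nabla f\|_{L^2(E_1)}+C\ell^{Q/2-3}\|wf\|_{L^2(E_1)}\le\Bigl(\frac{Ck}\ell\Bigr)^j.
\]
We conclude by~\eqref{e.mv}.
\end{proof}

The restriction to $|\theta|\le\eta/\ell$ in Step 1 is essential, because for larger $\theta$ the phases $z_i(\gamma)\cdot\theta$ can all be multiples of $2\pi$. However, a frequency of size $1/s$ is a low frequency for balls of radius $s$. It is damped by $e^{-cs}$ over a distance of order $s$, and this can be repeated $\ell/s$ times.

To separate the frequencies with exponential accuracy we use the polynomials
\[
b_k(t):=\sum_{j=k}^{2k}\binom{2k}jt^j(1-t)^{2k-j}.
\]
They satisfy $0\le b_k\le1$ on $[0,1]$, and $1-b_k(t)\le(4t(1-t))^k\le(3/4)^k$ on $[\frac34,1]$. Moreover,
\begin{equation}\label{e.bezout}
b_k(t)=t^k\,\hat b_k(t),\qquad1-b_k(t)=(1-t)^k\,\check b_k(t),
\end{equation}
where $\hat b_k$ and $\check b_k$ have degree at most $k$, and the absolute values of their coefficients sum to at most $8^k$.

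\begin{lemma}[High frequencies]\label{l.high}
For each $\ell\ge C$ there is a trigonometric polynomial $\Pi$ of degree at most $C\ell^2$, with $0\le\Pi\le1$, such that
\[
[1-\Pi]_{C\ell}\le Ce^{-c\ell}\qquad\text{and}\qquad\Pi(\theta)\le e^{-c\ell}\quad\text{for }|\theta|\ge\frac\eta{2\ell}.
\]
\end{lemma}

\begin{proof}
Let $s_0$ be a large power of two, and let $L\in[\ell,2\ell)$ be a power of two. For $s\in\{s_0,2s_0,\dots,L\}$, take a $Cs$--Lipschitz function with values in $[0,1]$ which vanishes outside $\{\eta/(8s)\le|\theta|\le\eta/s\}$ and equals one on the band
\[
\{\eta/(4s)\le|\theta|\le\eta/(2s)\}.
\]
Let $W_s$ be its Jackson approximant of degree $s_0s$. The error is at most $C/s_0$. Thus $W_s/C$ satisfies the hypotheses of Lemma~\ref{l.low} at scale $s$ with $k=s/s_0$, where $C$ is independent of $s_0$. It follows that $[W_s^k]_{Cs}\le(C/s_0)^k$. Fix $s_0$ so large that this is at most $16^{-k}$ and that $W_s\ge\frac34$ on the band. Since $k$ divides $L$, we obtain from~\eqref{e.product} that
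\begin{equation}\label{e.band}
[W_s^L]_{CL}\le16^{-L}.
\end{equation}

For the remaining frequencies, set $W_0:=1-\prod_{l=1}^p\cos^{2J}(\theta_l/2)$, with $J$ so large that $W_0\ge\frac34$ for $|\theta|\ge\eta/(2s_0)$. Since $W_0(0)=0$, the operator $W_0(T)$ is a fixed linear combination of central differences. The Poincar\'e and Caccioppoli inequalities and~\eqref{e.mv} give $[W_0]_t\le C/t$ for $t\ge C$. Hence $[W_0]_C\le\frac1{16}$, and~\eqref{e.band} also holds for $s=0$.

Define
\[
\Pi:=\prod_{s\in\{0,s_0,2s_0,\dots,L\}}\bigl(1-b_L(W_s)\bigr).
\]
Its degree is at most $CL^2$. If $|\theta|\ge\eta/(2\ell)$, then $W_s(\theta)\ge\frac34$ for some $s$, so $\Pi(\theta)\le(3/4)^L$. By telescoping,
\[
1-\Pi=\sum_sW_s^L\cdot\Bigl(\hat b_L(W_s)\prod_{s'<s}\bigl(1-b_L(W_{s'})\bigr)\Bigr).
\]
The factor in large parentheses has degree at most $CL^2$ and is bounded by $8^L$. By~\eqref{e.product}, \eqref{e.multiplier} and~\eqref{e.band}, we get $[1-\Pi]_{CL}\le C2^{-L}\log L$.
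\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.central}]
Let $\delta_j(\theta):=e^{iz_j\cdot\theta}-1$. We first show that
\begin{equation}\label{e.central}
[\delta_1\cdots\delta_k]_{C\ell}\le\Bigl(\frac{Ck}\ell\Bigr)^k\qquad\text{if }\ell\ge C,\ k\le\ell\text{ and }|z_j|\le\ell\text{ for all }j.
\end{equation}
Let $\chi(\theta)$ be a $C\ell$--Lipschitz cutoff which equals one for $|\theta|\le\eta/(2\ell)$ and vanishes for $|\theta|\ge\eta/\ell$. Let $\sigma_j$ be the Jackson approximant of $\chi\delta_j$ of degree $\ell^2/k$, and put $\sigma_j':=\delta_j-\sigma_j$. Then $\sigma_j/C$ satisfies~\eqref{e.symbol}. The polynomial $\sigma_j'$ has degree at most $\ell^2/k$. It is bounded by $C$ everywhere, and by $Ck/\ell$ for $|\theta|\le\eta/(2\ell)$. We write
\[
\delta_1\cdots\delta_k=(1-\Pi)\delta_1\cdots\delta_k+\sum_{I\subseteq\{1,\dots,k\}}\Bigl(\prod_{j\in I}\sigma_j\Bigr)\Bigl(\Pi\prod_{j\notin I}\sigma_j'\Bigr).
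\]
Since $e^{-c\ell}\le(k/(c\ell))^k$, Lemma~\ref{l.high} gives the required bound for the first term. It also gives
\[
\Bigl\|\Pi\prod_{j\notin I}\sigma'_j\Bigr\|_{L^\infty}\le C^k\Bigl(\frac k\ell\Bigr)^{k-|I|}.
\]
Combining this with~\eqref{e.multiplier}, Lemma~\ref{l.low} and~\eqref{e.product}, we obtain~\eqref{e.central}.

Now choose $\ell=cR$ so that the radius $C\ell$ in~\eqref{e.central} is at most $R/2$. Each $z$ with $|z|\le AR$ is a sum of a bounded number of elements of norm at most $\ell$, and $D_{z+z'}=T_{z'}D_z+D_{z'}$. Thus $D_{z_1}\cdots D_{z_k}$ is a sum of at most $C^k$ products covered by~\eqref{e.central}, each composed with some $T_z$ with $|z|\le CkR$. Such a translation moves points by at most $C(kR)^{1/2}\le R/2$.
\end{proof}

We turn to differences in the remaining directions. From now on $p=0$ is allowed.

\begin{lemma}[Bounds for mixed differences]\label{l.mixed}
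Let $j\le k$ and $R\ge Ck$, and let $u$ be a solution in $B_R$. Suppose that each of $g_1,\dots,g_j$ is either one of $e_1,\dots,e_d$ or an element $z\in\Z^p$ with $|z|\le pR$. Then
\[
\|D_{g_1}\cdots D_{g_j}u\|_{R/2}\le(Ck/R)^j\|u\|_R.
\]
\end{lemma}

\begin{proof}
Fix $i\le d$. For $x=\gamma y$ with $y\in\Box$, put $x':=\gamma e_iy$. Then $\dist(x,x')\le C$, and~\eqref{e.conj} gives
\begin{equation}\label{e.split}
D_{e_i}v(x)=\bigl(v(x')-v(x)\bigr)+D_{z_i(\gamma)}v(x'),\qquad|z_i(\gamma)|\le C(1+\dist(o,x)).
\end{equation}
We claim that, if $s\ge C$ and $v$ is a solution in $B_s(x)$, then
\begin{equation}\label{e.lip}
|v(x')-v(x)|\le\frac Cs\sup_{B_s(x)}|v|.
\end{equation}
By periodicity we may assume $x\in\Box$. The left side is then $|D_{e_i}v(x)|$, which is at most $C\|D_{e_i}v\|_{\underline L^2(B_{s/4}(x))}$ by~\eqref{e.mv}. We estimate this norm by using~\eqref{e.split} at each point of the ball. The first term is controlled by the Poincar\'e inequality on the translates of $\cO$, followed by the Caccioppoli inequality. The second is controlled by Proposition~\ref{p.central} with $k=1$. This proves~\eqref{e.lip}.

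Choose $A\ge p$ so that $|z_i(\gamma)|\le AR$ in~\eqref{e.split} for all $x\in B_R$. For $a+b\le k$, let $S_{a,b}(r)$ be the supremum of $\|v\|_r$ over all functions $v$ obtained from $u$ by applying $a$ differences $D_{e_i}$ with $i\le d$ and $b$ differences $D_z$ with $|z|\le AR$. Since $R\ge Ck$, all these functions are solutions in $B_{3R/4}$. Central differences commute with all the others. With $s:=R/(8k)$, it therefore follows from~\eqref{e.split} and~\eqref{e.lip} that
\[
S_{a+1,b}(r)\le\frac{Ck}RS_{a,b}(r+s)+S_{a,b+1}(r+s)\qquad\bigl(a+b<k,\ r+s\le\tfrac58R\bigr).
\]
Proposition~\ref{p.central} gives $S_{0,b}(\frac58R)\le(Ck/R)^b\|u\|_R$. Induction on $a$ completes the proof.
\end{proof}

Lemma~\ref{l.mixed} gains only one power of $R$ from a central difference, even one of unit length. To get the two powers needed for a Taylor expansion, we first smooth $u$ in the central directions.

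\begin{lemma}[Taylor expansion along orbits]\label{l.taylor}
Let $R\ge C(m+1)$, and let $u$ be a solution in $B_R$ with $\|u\|_R\le1$. There is $P\in\P_m\otimes H^1(\cO)$ such that
\[
\|u(\gamma\,\cdot)-P(\gamma,\cdot)\|_{H^1(\cO)}\le\Bigl(\frac{Cr}R\Bigr)^{m+1}\qquad\text{if }\rho(\gamma)\le r\text{ and }m+1\le r\le cR.
\]
\end{lemma}

\begin{proof}
Let $k:=m+2$. Let $S$ be the average of $T_z$ over $z\in\{0,\dots,\lfloor R\rfloor-1\}^p$, and set $v:=b_k(S)u$. The operator $S-1$ is an average of differences $D_z$ with $|z|\le pR$. By~\eqref{e.bezout} and Lemma~\ref{l.mixed},
\begin{equation}\label{e.uv}
\|u-v\|_{R/4}\le(Ck/R)^k.
\end{equation}
For $l>d$ we have $D_{e_l}S=\lfloor R\rfloor^{-1}D_zS'$, where $z=e_l^{\lfloor R\rfloor}$ and $S'$ is an average of central translations. Since $v=\hat b_k(S)S^ku$, Lemma~\ref{l.mixed} shows that any $j\le k$ of the differences $D_{e_l}$, $l>d$, applied to $v$ produce a solution bounded by $8^k(Ck/R^2)^j$ in $B_{R/4}$.

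Fix $x$ within distance one of $\cO$, and define $f(\xi):=v(e_1^{\xi_1}\cdots e_n^{\xi_n}x)$ for $\xi\in\Z^n$. Its forward differences are
\[
\Delta^\alpha f(\xi)=\bigl(T_{e_n}^{\xi_n}D_{e_n}^{\alpha_n}\cdots T_{e_1}^{\xi_1}D_{e_1}^{\alpha_1}v\bigr)(x).
\]
We apply the central differences first. We then use Lemma~\ref{l.mixed} successively for $D_{e_1}^{\alpha_1},\dots,D_{e_d}^{\alpha_d}$, reducing the radius by a fixed factor each time. The result is
\[
|\Delta^\alpha f(\xi)|\le C^kk^{|\alpha|}R^{-\deg\alpha}\qquad\text{if }|\alpha|\le k\text{ and }|\xi_i|\le(cR)^{\nu_i}\text{ for all }i.
\]

Define $P(\xi,x):=\sum_{\deg\alpha\le m}\binom\xi\alpha\Delta^\alpha f(0)$. In one variable, the error of the Newton expansion of order $j-1$ at an integer $t$ is at most $|\binom tj|\max_{|t'|\le|t|}|\Delta^jf(t')|$. We expand in one variable at a time, as far as the condition $\deg\alpha\le m$ permits. The multi-indices of the error terms then satisfy $m<\deg\alpha\le m+2$. If $|\xi_i|\le r^{\nu_i}$ for all $i$, then $|\binom\xi\alpha|\le3^{|\alpha|}r^{\deg\alpha}/\alpha!$. Hence
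\[
|f(\xi)-P(\xi,x)|\le C^k\Bigl(\frac rR\Bigr)^{m+1}\sum_\alpha\frac{k^{|\alpha|}}{\alpha!}\le\Bigl(\frac{Cr}R\Bigr)^{m+1}.
\]
By~\eqref{e.uv}, the same bound holds for $|u(\gamma x)-P(\gamma,x)|$. This difference is a solution in the variable $x$, so the Caccioppoli inequality gives the bound in $H^1(\cO)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.analyticity}, (i)$\Rightarrow$(ii)]
Assume $\|u\|_R\le1$, and let $P$ be given by Lemma~\ref{l.taylor}.

\emph{Step 1.} We glue the local expansions together. Choose $\chi\in C_c^\infty(\cO)$ whose $\Gamma$--translates sum to one. For $x\in M$ define $\widetilde\Psi(x)\in\P_m$ by
\[
\widetilde\Psi(x)(g):=\sum_{\gamma'\in\Gamma}\chi(\gamma'^{-1}x)\,P(g\gamma',\gamma'^{-1}x),
\]
and let $q(x)$ be the value of $\widetilde\Psi(x)$ at the identity. We have $\widetilde\Psi(\gamma x)(g)=\widetilde\Psi(x)(g\gamma)$, and so $q(\gamma x)=\widetilde\Psi(x)(\gamma)$. For $x\in\cO$ only a fixed finite set of $\gamma'$ contributes to the sum. Lemma~\ref{l.taylor} therefore gives
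\begin{equation}\label{e.uq}
\|(u-q)(\gamma\,\cdot)\|_{H^1(\cO)}\le\Bigl(\frac{Cr}R\Bigr)^{m+1}\qquad\text{if }\rho(\gamma)\le r\text{ and }m+1\le r\le cR.
\end{equation}
The function $\Psi(x)(g):=\widetilde\Psi(x)(g\Phi(x)^{-1})$ is periodic in $x$, and $q=\Psi^\sharp$.

\emph{Step 2.} We correct $q$ to a solution. The value of $\nabla\cdot\a\nabla\widetilde\Psi$ at $\gamma$ is $(\nabla\cdot\a\nabla q)(\gamma\,\cdot)$. Since $u$ is a solution,~\eqref{e.uq} with $r=m+1$ and the first bound in~\eqref{e.norms} imply
\[
\|\nabla\cdot\a\nabla\widetilde\Psi\|_{H^{-1}(\cO;\P_m)}\le\Bigl(\frac{C(m+1)}R\Bigr)^{m+1}.
\]
By~\eqref{e.D}, $\cD\Psi$ is the right translate of $-\nabla\cdot\a\nabla\widetilde\Psi$ by $\Phi^{-1}$. Right translation by $\exp Y$ acts on $\P_m$ as the operator $e^Y$. By~\eqref{e.small}, right translation by $\Phi(x)^{-1}$ is thus bounded in $C^1(\overline\cO)$ as an operator-valued function, uniformly in $m$. Consequently
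\[
\|\cD\Psi\|_{H^{-1}(M_0;\P_m)}\le\Bigl(\frac{C(m+1)}R\Bigr)^{m+1}.
\]
Let $\Psi_0$ be given by Lemma~\ref{l.correct}, and set $\psi:=\Psi_0^\sharp\in\A_m^0$. If $\rho(\gamma)\le r$ and $r\ge m+1$, the second bound in~\eqref{e.norms} gives
\[
\|(q-\psi)(\gamma\,\cdot)\|_{L^2(\cO)}\le C^{m+1}\Bigl(\frac r{m+1}\Bigr)^m\Bigl(\frac{m+1}R\Bigr)^{m+1}\le\Bigl(\frac{Cr}R\Bigr)^{m+1}.
\]
We combine this with~\eqref{e.uq} and apply~\eqref{e.mv} to $u-\psi$ in unit balls. This proves~\eqref{e.Cm1} for $m+1\le r\le cR$. In particular $\|\psi\|_{cR}\le C^{m+1}$, so $\|\psi\|_R\le C^{m+1}$ by~\eqref{e.growth}. After enlarging $C$, we obtain~\eqref{e.Cm1} for $cR\le r\le R$ as well.
\end{proof}

\section{Singular groups}\label{s.singular}

In this section we disprove~\eqref{e.weak} when $\g$ is singular. Constants may now depend on $\a$. We begin with the eigenvalue problem needed in step three and higher.

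\begin{lemma}\label{l.pencil}
Let $\R^d=K\oplus K^\perp$, with both summands nontrivial and with coordinates $(y,x)$. Let $A=\sum_aq_a(x)\,dy_a+A'(x)$, where the $q_a$ are real quadratic forms on $K^\perp$ and $A'$ is a real one-form on $K^\perp$ with homogeneous quadratic coefficients. Suppose that $q_s:=\sum s_aq_a$ is nondegenerate for every $s\in K\setminus\{0\}$, and set
\[
H(\zeta):=\sum_a(\zeta_a+q_a(x))^2+(-i\nabla_x+A')^2.
\]
Then there are $\zeta\in K\otimes\mathbb C$ and a smooth function $f\not\equiv0$ on $K^\perp$ such that $H(\zeta)f=0$ and $|f(x)|\le C_Ne^{-N|x|}$ for every $N$.
\end{lemma}

\begin{proof}
We define $H(\zeta)$ by its quadratic form, whose domain does not depend on $\zeta$.

\emph{Step 1.} We show that, uniformly for real $\zeta$,
\begin{equation}\label{e.coercive}
H(\zeta)\ge c\bigl((-i\nabla+A')^2+\langle x\rangle\bigr),\qquad\langle x\rangle:=(1+|x|^2)^{1/2}.
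\end{equation}
Let $f\in C_c^\infty$ and $E:=\langle H(\zeta)f,f\rangle$. The diamagnetic inequality gives $\|\nabla|f|\|_{L^2}^2\le E$. The vector field $\nabla q_1/\langle x\rangle$ and its divergence are bounded, and $|\nabla q_1(x)|\ge c|x|$. Integrating the divergence of $(\zeta_1+q_1)\nabla q_1/\langle x\rangle$ against $|f|^2$, we find
\[
\int\frac{|x|^2}{\langle x\rangle}|f|^2\le CE+CE^{1/2}\|f\|_{L^2}.
\]
By the Poincar\'e inequality, $\|f\|_{L^2}^2$ is at most $CE$ plus a constant times the left side. Hence $\int\langle x\rangle|f|^2\le CE$, which gives~\eqref{e.coercive}.

The diamagnetic and Golden--Thompson inequalities now yield
\[
\Theta(t,\zeta):=\tr e^{-tH(\zeta)}\le Ct^{-C}e^{-ct}.
\]
So there is an integer $J$ for which the Schatten norms $\|(H(\zeta)+\mu)^{-1/2}\|_J$, $\mu\ge0$, are bounded and tend to zero as $\mu\to\infty$, uniformly for real $\zeta$.

Suppose that $H(\zeta)f=0$ for some complex $\zeta$, with $f$ in the form domain. Test the equation with $e^{2\min(N|x|,L)}f$ and take real parts. By~\eqref{e.coercive},
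\[
\int\bigl(c\langle x\rangle-N^2-|\operatorname{Im}\zeta|^2\bigr)e^{2\min(N|x|,L)}|f|^2\le0.
\]
Letting $L\to\infty$ shows that $e^{N|x|}f\in L^2$ for every $N$. The pointwise bound follows from interior elliptic estimates, since the coefficients are polynomials. It thus remains to prove that $H(\zeta)$ fails to be injective for some complex $\zeta$.

\emph{Step 2.} We compute the Fourier transform of $\Theta$ in $\zeta$. Let $k_t$ be the heat kernel of $(-i\nabla+A)^2$ on $\R^d$. The kernel of $e^{-tH(\zeta)}$ is $\int_Kk_t((0,x),(s,x'))e^{i\zeta\cdot s}\,ds$. By the Feynman--Kac--It\^o formula~\cite{Si2},
\[
k_t((0,x),(s,x))=g_t(s)\,\mathbb E\,e^{iS(x)},\qquad S(x):=\int A((0,x)+\beta)\circ d\beta.
\]
Here $g_t(s):=(4\pi t)^{-d/2}e^{-|s|^2/4t}$, and $\beta$ is the Brownian bridge from $0$ to $(s,0)$ in time $t$ for the generator $\Delta$.

Since $A$ is quadratic, $S$ is a real polynomial of degree two in $x$. Its quadratic part is the deterministic form $q_s$. For $s\ne0$ it therefore has a single critical value $S^*_{s,t}$, and the formula for Gaussian integrals gives
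\[
\int e^{-\delta|x|^2+iS(x)}\,dx\longrightarrow\varkappa(s)\,e^{iS^*_{s,t}}\qquad\text{as }\delta\downarrow0.
\]
The Fresnel factor $\varkappa$ is deterministic, continuous and nowhere zero on $K\setminus\{0\}$. The integrals are bounded in modulus by $|\varkappa(s)|$.

Let $\varphi$ be a Schwartz function on $K$ such that $\widehat\varphi(s):=\int e^{i\zeta\cdot s}\varphi(\zeta)\,d\zeta$ has compact support in $\{s_1\ne0\}$. We insert $e^{-\delta|x|^2}$ into the trace and let $\delta\downarrow0$. Dominated convergence gives
\[
I(t):=\int\Theta(t,\zeta)\varphi(\zeta)\,d\zeta=\int\widehat\varphi(s)\varkappa(s)g_t(s)\,\mathbb E\,e^{iS^*_{s,t}}\,ds.
\]
In particular $I(t)/t$ is integrable, and
\begin{equation}\label{e.loop}
\int_0^\infty I(t)\,\frac{dt}t=\int\widehat\varphi\,\varkappa\,\mathcal N,\qquad\mathcal N(s):=\int_0^\infty g_t(s)\,\mathbb E\,e^{iS^*_{s,t}}\,\frac{dt}t.
\end{equation}
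By Brownian scaling, $S^*_{\ep s,\ep^2t}$ has the law of $\ep^3S^*_{s,t}$. Hence, for every $s\neq0$,
\begin{equation}\label{e.nonzero}
\lim_{\ep\downarrow0}\ep^d\mathcal N(\ep s)=\int_0^\infty g_t(s)\,\frac{dt}t>0.
\end{equation}

\emph{Step 3.} Suppose that $H(\zeta)$ is injective for every complex $\zeta$. Write
\[
H(\zeta)=H(0)^{1/2}(1+\mathcal T(\zeta))H(0)^{1/2}.
\]
Then $\mathcal T$ is a quadratic polynomial in $\zeta$ with values in the $J$th Schatten class. The regularized determinant $\det_J(1+\mathcal T(\zeta))$ is entire, has no zeros, and is bounded by $\exp(C(1+|\zeta|)^{2J})$; see~\cite[Chapter 9]{Si1}. Its logarithm is therefore a polynomial of degree at most $2J$.

Let $\partial:=\partial/\partial\zeta_1$. For real $\zeta$ and $\mu\ge0$, define
\[
\mathcal R:=(H(\zeta)+\mu)^{-1},\qquad\mathcal F(\mu,\zeta):=\tr\partial^{2J}\bigl[(\partial H)\mathcal R\bigr].
\]
The operator under the trace is a linear combination of products of $a$ factors $(\partial H)\mathcal R$ and $b$ factors $\mathcal R$, with $a+2b=2J+1$. Since $\|(\partial H)\mathcal R^{1/2}\|\le2$, we have $|\mathcal F|\le C\|\mathcal R^{1/2}\|_J^{2J+1}$. This tends to zero as $\mu\to\infty$, uniformly in $\zeta$. Next, recall that
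\[
\partial\log{\det}_J(1+\mathcal T)=\tr\Bigl[(\partial\mathcal T)\Bigl((1+\mathcal T)^{-1}-\sum_{j<J-1}(-\mathcal T)^j\Bigr)\Bigr].
\]
Applying $\partial^{2J}$ removes the polynomial terms. By cyclicity of the trace,
\[
\mathcal F(0,\zeta)=\partial^{2J+1}\log{\det}_J(1+\mathcal T(\zeta))=0.
\]
Finally, $\partial\tr\mathcal R^J=-J\tr[(\partial H)\mathcal R^{J+1}]$, and so
\[
\partial_\mu^J\mathcal F=(-1)^{J-1}(J-1)!\,\partial^{2J+1}\tr\mathcal R^J=(-1)^{J-1}\partial^{2J+1}\int_0^\infty t^{J-1}e^{-\mu t}\Theta(t,\zeta)\,dt.
\]

With $\varphi$ as in Step 2, we can write $\varphi=\partial^{2J+1}\varphi_0$ for a Schwartz function $\varphi_0$. By the last display, the functions
\[
\mu\mapsto\int\mathcal F(\mu,\zeta)\varphi_0(\zeta)\,d\zeta\qquad\text{and}\qquad\mu\mapsto\int_0^\infty e^{-\mu t}I(t)\,\frac{dt}t
\]
have the same $J$th derivative. Both tend to zero at infinity, so they coincide. Taking $\mu=0$ shows that the integral in~\eqref{e.loop} vanishes for every such $\varphi$. Thus $\mathcal N=0$ almost everywhere, which contradicts~\eqref{e.nonzero}.
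\end{proof}

By~\eqref{e.ahom}, we may change the basis $X_1,\dots,X_d$ of $V$ so that $\ahom_{ij}=\delta_{ij}$ for $i,j\le d$. We use this basis for the rest of the section and declare it orthonormal. The principal part of the homogenized operator is then $\sum_{j\le d}X_j^2$.

\begin{lemma}\label{l.profile}
Let $\g$ be singular. There are a proper subspace $K\subset V$ and a smooth function $F\not\equiv0$ on $V=K\oplus K^\perp$ satisfying
\begin{equation}\label{e.decay}
|F(y,x)|\le C_Ne^{C|y|-N|x|}\qquad\text{for every }N,
\end{equation}
and there are smooth functions $U_\ep$ on $G$, $\ep\in(0,1]$, with $|U_\ep(g)|=|F(\ep h(g))|$, such that the following holds. For each fixed $T$, uniformly on $\{|h|\le T/\ep\}$,
\begin{equation}\label{e.approx}
X_{i_1}\cdots X_{i_j}U_\ep=O(\ep^j)\quad(j\le3),\qquad\sum_{i,j\le n}\ahom_{ij}X_jX_iU_\ep=O(\ep^3).
\end{equation}
\end{lemma}

\begin{proof}
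Let $\nu\in\{2,3\}$, and let $\lambda$ be a linear functional on $\g_2$ which vanishes on $\g_{\nu+1}$. Both will be chosen below. Since $[\g_2,\g_2]\subseteq\g_4$, the map $\exp Y\mapsto\lambda(Y)$ is a homomorphism on $\exp\g_2$. Define
\[
U_\ep(\exp Y\exp v):=e^{i\ep^\nu\lambda(Y)}F(\ep v),\qquad Y\in\g_2,\ v\in V.
\]
We compute the action of $\g$ on functions of this form from the Baker--Campbell--Hausdorff formula. An element $Y\in\g_2$ acts as multiplication by $i\ep^\nu\lambda(Y+[v,Y])$. For $j\le d$, the field $X_j$ acts as
\[
\frac\partial{\partial v_j}+i\ep^\nu\lambda\Bigl(\frac12[v,X_j]+\frac13[v,[v,X_j]]\Bigr).
\]
In the variable $\bar v:=\ep v$, these operators are respectively $O(\ep^2)$ and $\ep(\partial_j+iA_j)+O(\ep^2)$. Here $O(\ep^2)$ stands for $\ep^2$ times a polynomial in $(\bar v,\ep)$, and
\[
A_j(\bar v):=\tfrac12\lambda([\bar v,X_j])\quad\text{if }\nu=2,\qquad A_j(\bar v):=\tfrac13\lambda([\bar v,[\bar v,X_j]])\quad\text{if }\nu=3.
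\]
Therefore~\eqref{e.approx} holds as soon as
\begin{equation}\label{e.magnetic}
(-i\nabla+A)^2F=0\quad\text{in }V.
\end{equation}

\emph{Case 1: $[v_0,V]+\g_3\ne\g_2$ for some $v_0\in V\setminus\{0\}$.} Take $\nu=2$ and a nonzero $\lambda$ which vanishes on $[v_0,V]+\g_3$. The form $dA=\lambda([\cdot,\cdot])$ on $V$ is nonzero and has a nontrivial kernel $K$. In suitable orthonormal coordinates it equals $\sum_jb_j\,dx_{2j-1}\wedge dx_{2j}$ with $b_j>0$. Then
\[
F(y,x):=\exp\Bigl(\bigl({\textstyle\sum_j}b_j\bigr)^{1/2}y_1-\frac14\sum_jb_j(x_{2j-1}^2+x_{2j}^2)\Bigr)
\]
satisfies~\eqref{e.decay} and~\eqref{e.magnetic}.

\emph{Case 2: $[v,V]+\g_3=\g_2$ for every $v\in V\setminus\{0\}$.} Then $\dim(\g_2/\g_3)\le d-1$. Since $\g$ is singular, $\g_3\ne0$. Take $\nu=3$ and a functional $\lambda$ which vanishes on $\g_4$ but not on $\g_3$. Let $K$ be the kernel of the map
\[
V\to(\g_2/\g_3)^*,\qquad v\mapsto\lambda([v,\cdot\,]).
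\]
This map is nonzero, and it is not injective for reasons of dimension. So $0\ne K\ne V$.

By the Jacobi identity, $dA$ at the point $\bar v=(y,x)$ is the form
\[
B_x(v,v')=\lambda([\bar v,[v,v']])=\lambda([x,[v,v']]).
\]
By the Jacobi identity again, it vanishes when $v,v'\in K$. Since it is closed, it equals $\sum_adq_a\wedge dy_a+dA'$, with $q_a$ and $A'$ homogeneous quadratic on $K^\perp$. Thus $A$ is gauge equivalent to $\sum q_a\,dy_a+A'$.

Let $s\in K$ and $x\in K^\perp$ be nonzero. The functional $\lambda([x,\cdot\,])$ is nonzero on $\g_2/\g_3$, and $[V,s]$ spans that space. Hence $dq_s(x)=B_x(\cdot,s)\ne0$, which means that $q_s$ is nondegenerate. Lemma~\ref{l.pencil} now applies. Up to a gauge factor of modulus one, $F(y,x):=e^{i\zeta\cdot y}f(x)$ satisfies~\eqref{e.decay} and~\eqref{e.magnetic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.analyticity}, (iii)$\Rightarrow$(i)]
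Suppose that $\g$ is singular and that~\eqref{e.weak} holds. After doubling $C$ and $\omega$, it holds for complex solutions. By periodicity it holds for balls centered at any point of $\Gamma o$.

\emph{Step 1.} We show that, for each fixed $T$, there are solutions $u_\ep$ in $B:=B_{T/\ep}$ with
\begin{equation}\label{e.homog}
\|u_\ep-U_\ep\circ\Phi\|_{\underline L^2(B)}=O(\ep).
\end{equation}
We use the usual two-scale expansion; compare~\cite{A1}. The map $h\circ\Phi$ is Lipschitz, so~\eqref{e.approx} applies on $\Phi(B)$. Set
\[
v_\ep:=U_\ep\circ\Phi+\sum_i\phi_i\,(X_iU_\ep)\circ\Phi,\qquad\mathbf j_i:=\a(\omega_i+\nabla\phi_i).
\]
Then $\a\nabla v_\ep=\sum_i\mathbf j_i(X_iU_\ep)\circ\Phi+O(\ep^2)$, with errors measured in $\underline L^2(B)$. We have $\nabla\cdot\mathbf j_i=0$, and $\omega_j\cdot\mathbf j_i=\ahom_{ij}+\nabla\cdot\mathbf s_{ij}$ for some periodic $L^2$ vector fields $\mathbf s_{ij}$. Hence~\eqref{e.chain} and~\eqref{e.approx} give
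\[
\nabla\cdot\a\nabla v_\ep=\nabla\cdot O(\ep^2)+O(\ep^3).
\]
Let $u_\ep$ be the solution with $u_\ep-v_\ep\in H^1_0(B)$. Functions in $H_0^1(B)$ satisfy $\|f\|_{L^2}\le CT\ep^{-1}\|\nabla f\|_{L^2}$, as one sees by summing the Poincar\'e inequality along the chains $\gamma e_1^j\cO$, $j\in\Z$. The energy estimate therefore gives~\eqref{e.homog}.

\emph{Step 2.} Fix a large $t$ and put $R:=t/\ep$. The set $h(\Gamma)$ is a lattice in $V$, and $K^\perp\ne0$. So there is $x_0\in\Gamma o\cap B_{CR}$ such that the $K^\perp$ component of $h\circ\Phi$ has length at least $R$ throughout $B_{2R}(x_0)$. For small $\ep$, we can join $x_0$ to $x_L=o$ by points $x_j\in\Gamma o\cap B_{CR}$ with $\dist(x_j,x_{j+1})\le(\tau-\tau^2)R$, where $L$ is independent of $t$ and $\ep$.

Apply Step 1 with $T$ a large multiple of $t$, and define
\[
m_j:=\limsup_{\ep\to0}\ \sup_{B_{\tau^2R}(x_j)}|u_\ep|,\qquad m_*:=\limsup_{\ep\to0}\ \max_j\sup_{B_R(x_j)}|u_\ep|.
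\]
By~\eqref{e.mv}, \eqref{e.homog} and~\eqref{e.decay},
\[
m_0\le C_Ne^{(C-N)t},\qquad m_*\le Ce^{Ct}.
\]
Since $F\not\equiv0$, we have $|U_\ep\circ\Phi|\ge c$ on some ball of radius $c/\ep$ contained in $B_{C/\ep}$. Hence $m_L\ge c$ for all large $t$. On the other hand, $B_{\tau^2R}(x_{j+1})\subseteq B_{\tau R}(x_j)$ and $\omega(R)\to0$ as $\ep\to0$. So~\eqref{e.weak} implies $m_{j+1}\le Cm_j^\alpha m_*^{1-\alpha}$. Iterating, we obtain
\[
c\le m_L\le C_N\exp\bigl((C-\alpha^LN)t\bigr).
\]
Choosing $N>C\alpha^{-L}$ and letting $t\to\infty$ gives a contradiction.
\end{proof}

\section{Consequences}\label{s.conseq}

The remaining statements follow from~\eqref{e.Cm1} by arguments modeled on those in~\cite[Section 4]{AKS}.

\begin{proof}[Proof of Corollary~\ref{c.exp}]
Apply~\eqref{e.Cm1} with $m+1=\lfloor\delta R\rfloor$ and $r=\delta R$, where $\delta$ is so small that $C\delta\le\frac12$.
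\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.Liouville}]
Let $\psi_m$ be given by~\eqref{e.Cm1} with $R=(m+1)/\delta$, which is admissible for small $\delta$. Taking $r=m+1$, we get $\|u-\psi_m\|_{m+1}\le(Ce\delta)^{m+1}$. If $Ce\delta\le\frac12$, the series $\psi_0+\sum_m(\psi_{m+1}-\psi_m)$ therefore converges to $u$, absolutely and locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.quc} and of Theorem~\ref{t.analyticity}, (ii)$\Rightarrow$(iii)]
We use only statement~(ii) and the bound~\eqref{e.growth}, which holds for every $\g$. Normalize $\|u\|_R=1$, and put $r:=\tau^2R$ and $\delta:=\|u\|_r\le1$. Let $1\le k\le cr$, and let $\psi$ be given by~\eqref{e.Cm1} with $m=k-1$. Then $\|\psi\|_r\le\delta+(C\tau^2)^k$. By~\eqref{e.growth},
\[
\|u\|_{\tau R}\le\|u-\psi\|_{\tau R}+(C/\tau)^k\|\psi\|_r\le(C_1\tau)^k+(C_1/\tau)^k\delta.
\]
The final bound also holds for $k=0$. Choose $\tau_0$ so that $C_1\tau\le\min(\frac12,\tau^{2\alpha})$ for $\tau\le\tau_0$. Let $k\ge0$ be the largest integer with $k\le cr$ and $\delta\le\tau^{2k}$. Then
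\[
\|u\|_{\tau R}\le2(C_1\tau)^k.
\]
If $k+1>cr$, the right side is at most $4\cdot2^{-cr}$. Otherwise $\tau^{2k+2}<\delta$, and it is at most $2\tau^{2\alpha k}\le2\tau^{-1}\delta^\alpha$. This proves the inequality in Theorem~\ref{t.quc}, and in particular~(iii).
\end{proof}

\end{document}
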